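\documentclass[reqno,12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\Dir}{\mathscr D}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fd}{\mathfrak d}
\newcommand{\rb}{\mathrm b}
\newcommand{\rf}{\mathrm f}
\newcommand{\per}{\mathrm{per}}
\newcommand{\one}{\mathbf 1}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ev}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
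\DeclareMathOperator{\Cp}{Cap}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Hypothesis}[Th]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rk}[Th]{Remark}

\title{Ultraviolet Renormalization of the Yukawa Model in $3+1$ Dimensions with an Arbitrarily Weak Form Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{center}\textbf{Abstract}\end{center}
We study a Dirac field and a scalar field in three space dimensions with the full Yukawa interaction, pair creation included. Each fermion leg of the vertex carries a form factor $\omega(k)^{-\eps/2}$. The value $\eps=0$ is the physical model, and we allow $\eps>0$ to be arbitrarily small. On a torus of any size and for any coupling strength, we remove the ultraviolet cutoff using finitely many counter-terms. After a unitary transformation, the Hamiltonians converge in norm resolvent sense and the time-zero fields converge strongly. The limit is interacting and does not depend on the cutoff function. The bounds on the Schwinger functions are uniform in the volume. The proof uses no cluster expansion. It combines boundedness of the fermion fields with Dyson--Schwinger equations, in an induction that descends from the cutoff scale.

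\section{Introduction and Main Result}

The Yukawa interaction $\varphi\bar\psi\psi$ is the simplest relativistic coupling between bosons and fermions. In $3+1$ dimensions it is critical: its coupling constant is dimensionless. Alvarez and M\o ller \cite{AM1,AM2} approach this case in the Hamiltonian picture, by putting a power-law form factor into the vertex and pushing its exponent towards the physical value. In \cite{AM2} they come arbitrarily close to that value, at every coupling strength, for a toy model whose interaction is linear in a scalar fermion field. Only the vacuum energy needs renormalization there. They present their result as a step towards the Yukawa model, which also needs an infinite mass shift.

The present paper carries out this program for the Yukawa model itself. The vacuum energy now diverges almost like $\Lambda^4$ and the squared boson mass almost like $\Lambda^2$. The number of divergent orders tends to infinity as the form factor is weakened.

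In $1+1$ dimensions the Yukawa Hamiltonian was constructed by Glimm and Jaffe \cite{Gl,GJ}. See \cite{Se,Le} for Euclidean constructions and \cite{CHP} for a stochastic approach. Magnen and S\'en\'eor \cite{MS} treated the Euclidean model in $2+1$ dimensions. In these two models the coupling constant has mass dimension $1$ and $\frac12$, whereas here it has dimension $\eps$. Hamiltonian results in $3+1$ dimensions, such as \cite{Ec} and the recent wave function renormalization in \cite{FHV}, concern models without fermion pair creation. Theories arbitrarily close to criticality have been controlled for bosonic $\Phi^4$ interactions \cite{CMW,DGR,EW} and for weakly coupled, purely fermionic interactions \cite{DFG}. We know of no earlier result of this kind for the Yukawa interaction.

The main obstacle is the large field problem. The interaction is cubic, and the only restoring force on a large boson field comes from the polarization of the Dirac sea. In the Euclidean picture that force is the logarithmic derivative of a determinant which may vanish, so it has no pointwise bound. In the Hamiltonian picture it is a bounded operator at each scale. We transfer this boundedness to the Euclidean setting by measuring bosonic events with a \emph{capacity}, a supremum over all insertions of normalized fermion fields. We then show that if large fields have small capacity at all scales above $\mu$, they have small capacity at the scale $\mu^{1-\theta}$, for a fixed $\theta>0$.

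Several tools are borrowed. Perturbation theory is estimated by Polchinski's method \cite{Po}. The use of an approximate solution of the flow equation, with a linear equation for the remainder, comes from \cite{DFG,DGR,GM}. The smoothing operators in our norms are modelled on those of Duch \cite{Du}. Positivity obtained by splitting a Dirac field into two Majorana fields is a standard device, see e.g.\ \cite{LJY}. The iteration over thresholds in Section~\ref{Sec-Large} is of De Giorgi type.

\subsection{The model}

Let $\TT_L^3$ be the torus of side $L$. Let $\mathcal H$ be the Fock space over $\TT^3_L$ of a real scalar field $\varphi$ of mass $m_\rb>0$ and a four-component Dirac field $\psi$ of mass $m>0$, and let $H_0\geq0$ be the free Hamiltonian. The one-particle Dirac operator is $\Dir=-i\alpha\cdot\nabla+m\Gamma$, so that $\bar\psi\psi=\psi^*\Gamma\psi$. With the Pauli matrices $\mathsf s_j$, we use the Majorana representation
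\[
\alpha_1=\mathsf s_1\otimes1,\quad \alpha_2=\mathsf s_3\otimes1,\quad \alpha_3=\mathsf s_2\otimes\mathsf s_2,\quad \Gamma=\mathsf s_2\otimes\mathsf s_1,\quad \Gamma'=\mathsf s_2\otimes\mathsf s_3 .
\]
These five matrices anticommute. The first three are real and the last two are imaginary. Put $\omega(k)=(k^2+m^2)^{1/2}$. Functions of the spatial momentum $k$ are identified with Fourier multipliers.

\begin{Hypothesis}[UV cutoff]\label{Hyp}
The function $\chi\in C^\infty(\RR^3)$ is even, takes values in $[0,1]$, is supported in the unit ball and equals $1$ near $0$. We write $\chi_\Lambda(k)=\chi(k/\Lambda)$.
\end{Hypothesis}

Set $\varphi_\Lambda=\chi_\Lambda\varphi$ and $\psi_\Lambda=\omega^{-\eps/2}\chi_\Lambda\psi$. The regularized Hamiltonian is
\begin{equation}\label{HLambda}
H_\Lambda=H_0+\int_{\TT_L^3}\Bigl(\lambda\,\varphi_\Lambda\,\psi_\Lambda^*\Gamma\psi_\Lambda+c_\Lambda\varphi_\Lambda+\tfrac12r_\Lambda\varphi_\Lambda^2\Bigr)d\mathbf x .
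\end{equation}
Wick ordering would only change $c_\Lambda$ and add a constant. Finitely many modes interact. For $r_\Lambda\geq0$ they form a matrix-valued harmonic oscillator with a linear perturbation. Hence $H_\Lambda$ is self-adjoint, and $e^{-\beta H_\Lambda}$ is of trace class for $\beta>0$.

\subsection{Removal of the cutoff, the main result}

Let $\mathfrak A$ be the $*$-algebra generated by the operators $\psi_j(g)$ and $e^{i\varphi(g)}$, where $g$ is a real trigonometric polynomial.

\begin{Th}[UV renormalized Hamiltonian]\label{MainTh}
Let $0<\eps\leq\frac14$ and $\lambda\in\RR\setminus\{0\}$, and assume Hypothesis~\ref{Hyp}. There are real counter-terms $c_\Lambda$ and $r_\Lambda$, which are polynomials in $\lambda$ of degree at most $2/\eps$ and do not depend on $L$, such that $r_\Lambda>0$ for large $\Lambda$ and the following holds for every $L>0$.

Let $E_\Lambda$ be the ground state energy of $H_\Lambda$. There exist a Hilbert space $\mathcal H_{\rm ren}$, a self-adjoint operator $H\geq0$ and a $*$-representation $\pi$ of $\mathfrak A$ on $\mathcal H_{\rm ren}$, and unitaries $U_\Lambda\colon\mathcal H\to\mathcal H_{\rm ren}$, such that as $\Lambda\to\infty$:
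\begin{enumerate}[label=\textup{(\arabic*)}]
\item $U_\Lambda e^{-\beta(H_\Lambda-E_\Lambda)}U_\Lambda^*\to e^{-\beta H}$ in trace norm for all $\beta>0$. In particular, $U_\Lambda(H_\Lambda-E_\Lambda)U_\Lambda^*\to H$ in norm resolvent sense.
\item $U_\Lambda AU_\Lambda^*\to\pi(A)$ strongly for all $A\in\mathfrak A$, and $t\mapsto\pi(e^{it\varphi(g)})$ is strongly continuous.
\end{enumerate}
Up to unitary equivalence, the pair $(H,\pi)$ does not depend on $\chi$.
\end{Th}

The second theorem gives bounds that are uniform in the volume, and shows that the limit is not free. Write $\psi_\Lambda=(\xi^1+i\xi^2)/\sqrt2$ with self-adjoint $\xi^1,\xi^2$, and put $\xi=(\xi^1,\xi^2)$, $\phi=\varphi_\Lambda$ and $\Phi=(\phi,\xi)$. The Dirac matrices act separately on $\xi^1$ and $\xi^2$. Let $\ev{\,\cdot\,}$ denote time-ordered expectations in imaginary time, in the Gibbs state of $H_\Lambda$ at inverse temperature $\beta$. The fields are extended to $x=(\tau,\mathbf x)\in\RR^4$ periodically, except that $\xi$ is antiperiodic in $\tau$. The free covariances of $\phi$ and $\xi$ are the periodizations of
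\begin{equation}\label{cov}
B=\chi_\Lambda^2(-\Delta+m_\rb^2)^{-1},\qquad S=w\,(\partial_\tau+\Dir)^{-1},\qquad\text{where } w=\omega^{-\eps}\chi_\Lambda^2 .
\end{equation}

\begin{Th}[Schwinger functions]\label{SchwingerTh}
Take the counter-terms of Theorem~\ref{MainTh} and let $L_0>0$. The following bounds hold uniformly in $\beta,L\geq L_0$, $\mu\geq1$ and large $\Lambda$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $g_1,\dots,g_n\in\mathcal S(\RR^4)$ have spatial momenta in $|k|\leq\mu$, then
\[
\bigl|\ev{\Phi_{i_1}(g_1)\cdots\Phi_{i_n}(g_n)}\bigr|\leq C_n\,\mu^{3n/2}\prod_j\|g_j\|_{L^1}.
\]
\item Let $g_0\in\mathcal S(\RR^4)$ and $g_1,g_2\in\mathcal S(\RR^4)^8$ have spatial momenta in $\frac12\leq|k|\leq1$, and put $g_j^\mu(x)=g_j(\mu x)$. If $\chi_\Lambda=1$ on $|k|\leq\mu$, then
\[
\Bigl|\mu^4\bigl\langle(B^{-1}\phi)(g_0^\mu)\,(S^{-1}\xi)(g_1^\mu)\,(S^{-1}\xi)(g_2^\mu)\bigr\rangle-\lambda\int g_0\,g_1^T\Gamma g_2\Bigr|\leq C\mu^{-\eps/4000}.
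\]
\end{enumerate}
For fixed $\beta$ and $L$, the Schwinger functions converge in $\mathcal S'$ as $\Lambda\to\infty$.
\end{Th}

By (2), the amputated three-point function of the limit tends to $\lambda$ at large momenta. Thus the limit is not Gaussian, and different couplings give different theories. By (1), the Schwinger functions also have tempered limit points as $\Lambda,\beta,L\to\infty$, and (2) applies to each of them.

\begin{rk}
\begin{enumerate}[label=\textup{(\roman*)}]
\item The first order correction to the Fock vacuum has squared norm of order $\Lambda^{3-2\eps}$. One should therefore not expect convergence without the unitaries $U_\Lambda$.
\item In \cite{AM2} the form factor acts on the boson. With a Dirac field it has to act on the fermions, since otherwise the fermion loop with four boson legs diverges.
\item We prove nothing about $\eps=0$, nor about uniqueness of the infinite volume limit. The form factor breaks Lorentz invariance. The restriction $\eps\leq\frac14$ only leaves out less singular models.
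\end{enumerate}
\end{rk}

\subsection{Outline of the paper}

In Section~\ref{Sec-Fields} we decompose the fields into scales and introduce the capacities. In Section~\ref{Sec-Pert} we define the counter-terms and bound the effective potential to all orders. In Section~\ref{Sec-Rem} we show that the effective force at scale $\mu$ approximates the true force, provided large fields have small capacity above that scale. Section~\ref{Sec-Large} is the core of the paper. There we derive an effective field equation with a restoring term and use it to prove the large field bound, Theorem~\ref{LargeTh}. In Section~\ref{Sec-Cutoff} we compare different cutoffs. The two main theorems are proved in Section~\ref{Sec-Proof}. Elementary kernel estimates are collected in Appendix~\ref{App}.

\subsection{Miscellaneous notation}

We fix
\[
\gamma=\frac{\eps}{100},\qquad\theta=\frac{\gamma}{20},\qquad\eps_n=n\eps-(n-1)\eta .
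\]
Here $\eta\in(0,\theta/2]$ is so small that $\eps_n>2$ whenever $n\eps>2$. For all other $n\geq1$ we have $\eps_n<2$.

Fix a smooth, radial, non-increasing function $\sigma$ with $\sigma(k)=1$ for $|k|\leq1$ and $\sigma(k)=0$ for $|k|\geq2$. Put $\sigma_\mu(k)=\sigma(k/\mu)$. Scales $\mu,\nu$ are always at least $1$, and a dot denotes the derivative with respect to the logarithm of the scale. Set
\[
h_\mu=\mu^{1+\eps-\theta},\qquad \ff_\mu=C_0\,\mu^{(3-\eps)/2},
\]
with $C_0$ so large that $L^{-3}\sum_kw\sigma_\mu\leq\ff_\mu^2$. The number $h_\mu$ is the threshold for large boson fields, and $\ff_\mu$ bounds the fermion field.

We assume throughout that $\Lambda$ is large and $\beta,L\geq L_0$. Constants may depend on $\eps$, $\lambda$, the masses, $L_0$ and auxiliary integers. They do not depend on $\Lambda$ or on the scales, nor on $\beta$ and $L$ unless we say so. They are uniform when $\chi$ runs through a bounded subset of $C^\infty$ whose elements equal $1$ on a fixed ball.

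\section{Euclidean Fields and their Calculus}\label{Sec-Fields}

\subsection{Scale decomposition}

Let $\TT=(\RR/\beta\mathbb Z)\times\TT_L^3$, $\cC=B\oplus S$ and $\cC_\mu=\sigma_\mu\cC=B_\mu\oplus S_\mu$. Explicitly,
\begin{equation}\label{Sexpl}
S(\tau,k)=\tfrac12\,w\,e^{-|\tau|\omega}\Bigl(\sgn\tau+\frac{\alpha\cdot k+m\Gamma}{\omega}\Bigr),\qquad\sgn0=0 .
\end{equation}
Let $\Phi_\mu=(\phi_\mu,\xi_\mu)$ be jointly Gaussian fields on $\TT$, such that the covariance of $\Phi_\mu$ and $\Phi_\nu$ is the periodization $\cC^\per_{\min(\mu,\nu)}$. The $\phi_\mu$ are random fields, with expectation $\EE_\rb$. The $\xi_\mu$ are anticommuting symbols, whose expectation $\EE_\rf$ is defined by Wick's rule. We write $\Phi=\Phi_\Lambda$, so that $\Phi_\mu=\Phi$ for $\mu\geq\Lambda$. The Fourier modes of $\Phi_\mu$ and $\Phi$ with $|k|\leq\mu$ are interchangeable in every expectation.

\begin{Def}
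A \emph{normalized field} of scale $\mu$ is an expression $\int g(\mathbf x)\xi_{\nu,j}(\tau,\mathbf x)d\mathbf x$ with $\nu\leq\mu$, $g$ real and $\|(w\sigma_\nu)^{1/2}g\|_{L^2(\TT_L^3)}\leq1$. A \emph{normalized monomial} $X$ of scale $\mu$ is a product of such fields, and $|X|\geq0$ is the number of factors. A \emph{bosonic function} of scale $\mu$ is a measurable function of $(\phi_\nu)_{\nu\leq\mu}$.
\end{Def}

For instance, the components of $\xi_\mu(x)/\ff_\mu$ and of $(\sigma_\kappa\xi_\mu)(x)/\ff_\kappa$ are normalized fields of scale $\mu$. Define
\[
V(\Phi)=\int_\TT\Bigl(\frac\lambda2\phi\,\xi^T\Gamma\xi+c_\Lambda\phi+\frac12r_\Lambda\phi^2\Bigr),\qquad
\ev{P}=\frac1Z\,\EE_\rb\EE_\rf\bigl[Pe^{-V(\Phi)}\bigr],\qquad\ev1=1,
\]
where the exponential of the first term stands for its power series. We will see in \eqref{rasym} that $r_\Lambda>0$. By the Feynman--Kac formula and the Dyson series, $Z=\Tr e^{-\beta H_\Lambda}/\Tr e^{-\beta H_0}$, and $\ev{\,\cdot\,}$ extends the expectation in Theorem~\ref{SchwingerTh}. Fermion fields at equal times are antisymmetrized.

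\begin{lem}\label{lem-bounded}
Every normalized monomial satisfies $|\EE_\rf X|\leq1$ and $|\ev X|\leq1$.
\end{lem}

\begin{proof}
Let $\nu_1<\dots<\nu_n$ be the scales occurring in $X$, and put $\sigma_{\nu_0}=0$ and $\sigma_{\nu_{n+1}}=1$. Take $n+1$ independent free Dirac fields, with Majorana components $\zeta_1,\dots,\zeta_{n+1}$. The operators $\sum_{i\leq j}[w(\sigma_{\nu_i}-\sigma_{\nu_{i-1}})]^{1/2}\zeta_i$ have the free time-ordered correlations of $\xi_{\nu_j}$, and for $j=n+1$ those of $\xi$. A real rotation of the index $i$, depending on $k$, shows that the enlarged system is the original one together with $n$ decoupled free fields. By the anticommutation relations, a normalized field is an operator of norm at most $1$. Both claims now follow from H\"older's inequality for Schatten norms,
\[
\bigl|\Tr\bigl(A_1e^{-\tau_1\widetilde H}\cdots A_le^{-\tau_l\widetilde H}\bigr)\bigr|\leq\Tr e^{-\beta\widetilde H}\prod_j\|A_j\|,\qquad \tau_j\geq0,\quad\sum_j\tau_j=\beta,
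\]
where $\widetilde H$ is the free or the interacting Hamiltonian of the enlarged system.
\end{proof}

The first bound shows that the power series above converges, with
\begin{equation}\label{crude}
\bigl|\EE_\rf[Xe^{-V}]\bigr|\leq\exp\Bigl(C_\Lambda\int_\TT|\phi|\Bigr).
\end{equation}

Let $\nabla$ denote the left functional derivative. The \emph{bare force} $J=\nabla V(\Phi)$ has the components
\[
J_\rb=\tfrac\lambda2\xi^T\Gamma\xi+c_\Lambda+r_\Lambda\phi,\qquad J_\rf=\lambda\phi\,\Gamma\xi .
\]
For a functional $G$, let $G'[Y]$ be its derivative in the direction $Y$. Let $\Delta_{\cC}$ be the second order operator that contracts one pair of fields with the covariance $\cC$, so that Wick's rule reads $\EE G=(e^{\Delta_\cC}G)(0)$. We use two identities. The first is the \emph{Dyson--Schwinger equation}
\begin{equation}\label{DS}
\bigl\langle(\Phi_\mu+\cC_\mu J)_i(x)\,P\bigr\rangle=\ev{\partial_{i,x}P},
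\end{equation}
where $\partial_{i,x}$ is the graded derivation that replaces a field in $P$ by its covariance with $\Phi_{\mu,i}(x)$. For the boson this is Gaussian integration by parts. For a fermion it is the expansion of a Pfaffian along a row, and no smoothness of $P$ in the boson fields is needed.

Next, let $P$ be a bounded bosonic function times a monomial, both of scale $\mu$. Then for $\nu\geq\mu$,
\begin{equation}\label{Ito}
\nu\partial_\nu\bigl\langle P\,G_\nu(\Phi_\nu)\bigr\rangle=\Bigl\langle P\Bigl(\dot G_\nu+\Delta_{\dot\cC_\nu^\per}G_\nu-G_\nu'[\dot\cC_\nu J]\Bigr)(\Phi_\nu)\Bigr\rangle .
\end{equation}
This is the formula for differentiating a Gaussian expectation with respect to its covariance. Only the covariances of $\Phi_\nu$ with itself and with $\Phi$ depend on $\nu$. Our functionals $G_\nu$ will be integrals of monomials with smooth, polynomially bounded bosonic coefficients, so \eqref{crude} justifies the differentiation.

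\subsection{Capacities}

\begin{Def}
For a function $F$ of the boson fields and $1\leq z\leq2$, let
\[
\Cp_{\mu,z}(F)=\sup_X\,z^{-|X|}\bigl|\ev{|F|\,X}\bigr|,
\]
where $X$ runs over the normalized monomials of scale $\mu$. For $s>0$ put
\[
\fq(\mu,z,s)=\Cp_{\mu,z}\bigl((|\phi_\mu(x)|/s-1)_+\bigr).
\]
\end{Def}

The capacity increases with $\mu$ and decreases with $z$. It is translation invariant, so $\fq$ does not depend on $x$. By \eqref{crude} it is finite on polynomials.

\begin{lem}\label{lem-cap}
There is a family of positive measures $\PP_Y$ of mass at most $1$, whose densities with respect to the Gaussian measure depend only on $\phi$, with the following properties. Each $\PP_Y$ has the form $\int F\,d\PP_Y=\ev{FX_Y}$ for a normalized monomial $X_Y$ of scale $\mu$. Moreover,
\begin{equation}\label{capeq}
\Cp_{\mu,z}(F)=\sup_Yz^{-|X_Y|}\int|F|\,d\PP_Y\qquad\text{and}\qquad|\ev{FX}|\leq z^{|X|}\Cp_{\mu,z}(F)
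\end{equation}
for all normalized monomials $X$ of scale $\mu$. In particular, the capacity is monotone and subadditive in $|F|$ and satisfies H\"older's inequality.
\end{lem}

\begin{proof}
Let $Y$ be a normalized monomial of scale $\mu$ in $\xi^1$ alone, and put
\[
\mathcal Z(Y)=\EE_\rf\Bigl[Y\exp\Bigl(-\frac\lambda2\int\phi\,(\xi^1)^T\Gamma\xi^1\Bigr)\Bigr].
\]
The matrix $i\Gamma'$ is a signed permutation matrix which anticommutes with $\Dir$ and $\Gamma$. Complex conjugation of kernels also changes the signs of $\Dir$ and $\Gamma$. Hence Wick's rule gives $\overline{\mathcal Z(Y)}=\mathcal Z(Y(i\Gamma'\,\cdot))$. Set $X_Y=Y(\xi^1)Y(i\Gamma'\xi^2)$. Then $\ev{FX_Y}=\int F\,d\PP_Y$, where $\PP_Y$ has the density
\[
Z^{-1}|\mathcal Z(Y)|^2\exp\Bigl(-\int\bigl(c_\Lambda\phi+\tfrac12r_\Lambda\phi^2\bigr)\Bigr).
\]
Its mass is at most $1$ by Lemma~\ref{lem-bounded}. A general monomial is $X=\pm Y_1(\xi^1)Y_2(\xi^2)$. For it, $|\mathcal Z(Y)|^2$ is replaced by $\pm\mathcal Z(Y_1)\mathcal Z(Y_2)$. By the Cauchy--Schwarz inequality, $|\ev{FX}|^2\leq\int|F|d\PP_{Y_1}\int|F|d\PP_{Y_2}$. Since $|X_{Y_j}|=2|Y_j|$, this gives \eqref{capeq}.
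\end{proof}

If $\nu\geq\min(2\mu,\Lambda)$, then
\begin{equation}\label{noise}
\phi_\mu=\sigma_\mu\phi_\nu+\zeta,
\end{equation}
where $\zeta(x)$ is Gaussian with variance at most $C\mu^2$ and is uncorrelated with $\phi$. So $\zeta$ has the same Gaussian law under each $\PP_Y$, up to the total mass.

\section{The Renormalized Perturbation Expansion}\label{Sec-Pert}

In this section we work on $\RR^4$, with formal power series in $\lambda$ and modulo constants. Define $V_\mu$ by $e^{-V_\mu}=\exp(\Delta_{\cC-\cC_\mu})e^{-V}$. Then $V_\mu=V$ for $\mu\geq\Lambda$, and
\begin{equation}\label{flow}
\dot V_\mu=-\Delta_{\dot\cC_\mu}V_\mu+\tfrac12V_\mu'[\dot\cC_\mu\nabla V_\mu].
\end{equation}
Let $V_\mu^{n,b,f}$ be the graded symmetric kernel of order $\lambda^n$ with $b$ boson legs and $f$ fermion legs. It is a finite sum of connected Feynman graphs. With one leg fixed at the origin, it is a finite measure of rapid decay.

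For such a kernel $W$, let $\|W\|_\mu$ be its total variation with the weight $(1+\mu\operatorname{diam})^M$. Here $\operatorname{diam}$ is the diameter of the set of legs, and $M\geq2$ is any fixed integer.

The fields are rough in time, so kernels with two legs need a weaker norm. Let $d=2$ for the boson and $d=1$ for the fermions, and put
\[
Q_\mu=\prod_{j=0}^3(1+\partial_j/\mu)^{-1},\qquad\cQ_\mu=Q_\mu^d,\qquad
\tn W_\mu=\begin{cases}\|\cQ_\mu W\|_\mu,&\text{if $W$ has two legs},\\ \|W\|_\mu,&\text{otherwise}.\end{cases}
\]
The operator $Q_\mu$ is convolution with a probability density.

\begin{Prop}[Counter-terms and power counting]\label{prop-power}
There are real polynomials $c_\Lambda=\sum_{n\leq2/\eps}\lambda^nc_n$ and $r_\Lambda=\sum_{n\leq2/\eps}\lambda^nr_n$, determined by the condition that $V_1^{n,1,0}$ and $V_1^{n,2,0}$ have integral zero for $n\leq2/\eps$. With these counter-terms, $V_\mu^{n,b,f}$ vanishes unless $b\leq n$, $b+f\leq n+2$ and $n-b$ is even. Its even part ($\iota=0$) and odd part ($\iota=1$) under $m\to-m$ satisfy
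\begin{equation}\label{power}
\tn{V_\mu^{n,b,f,\iota}}_\mu\leq C\mu^{\fd},\qquad\fd=4-b-\tfrac{3-\eps}2f-\iota-\eps_n .
\end{equation}
For $\mu\leq\Lambda$ we also have $\|V_\mu^{n,b,f,\iota}\|_\mu\leq C(\Lambda/\mu)^2\mu^\fd$.
\end{Prop}

\begin{proof}
We use induction on $n$ and, for fixed $n$, downward induction on $b+f$. The restrictions on $b$ and $f$ are preserved by \eqref{flow}.

\emph{Step I:} Symmetries. Suppose that the counter-terms chosen so far are real, with $c_j$ odd and $r_j$ even in $m$. The model is then invariant under $m\to-m$ combined with either of the substitutions
\[
(\phi,\xi)\to(-\phi,\Gamma\Gamma'\xi),\qquad(\phi(x),\xi(x))\to(-\phi(-x),i\xi(-x)),
\]
as one checks from \eqref{Sexpl}. By the first, a kernel with $f=0$ has $\iota\equiv b$ modulo $2$. By the second, the kernel with $(b,f,\iota)=(0,2,0)$ is odd in $x$, so its integral is zero. The kernel with $(b,f)=(2,0)$ is even in $x$. Kernels with $f=0$ are real, by the conjugation used in Lemma~\ref{lem-cap}. The counter-terms chosen in Step III therefore have the assumed properties too.

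\emph{Step II:} We claim that $\tn{\dot V_\nu^{n,b,f,\iota}}_\nu\leq C\nu^\fd$. We use Lemma~\ref{lem-cov}. The first term in \eqref{flow} involves a kernel with at least three legs, and the sup norm of $\dot\cC_\nu$ gives the claim.

In the second term, kernels with one leg do not contribute, because $\dot\cC_\nu$ annihilates constants. Write $\dot\cC_\nu=\cQ_\nu(\cQ_\nu^{-1}\dot\cC_\nu)$ and let $\cQ_\nu$ act on a factor with two legs, if there is one. If both factors have two legs, then so does the product, and the $\cQ_\nu$ in its norm acts on the other factor. The exponents add up to at most $\fd$, since $\eps_{n_1}+\eps_{n_2}\geq\eps_{n_1+n_2}$ and every factor that is odd in $m$ gains $\nu^{-1}$.

\emph{Step III:} Integration. The kernel with $n=1$ and three legs is the bare vertex, for which $\fd=0$. By Step I, every other non-zero kernel with at least three legs has $\fd<0$. It vanishes at scale $\Lambda$, and we integrate from $\Lambda$ down to $\mu$.

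Write a kernel with two legs as $v_\nu\delta+W_\nu$, where $v_\nu$ is its integral. Then $|\dot v_\nu|+\tn{\dot W_\nu}_\nu\leq C\nu^\fd$ and $W_\Lambda=0$. The moments of $\dot W_\nu$ of order less than $d$ vanish, and $\fd<d$ because $n\geq2$. Lemma~\ref{lem-Q} gives
\[
\tn{W_\mu}_\mu\leq C\int_\mu^\infty(\mu/\nu)^d\,\nu^\fd\,\frac{d\nu}\nu\leq C\mu^\fd .
\]

It remains to treat the numbers $v_\nu$, among which we count the kernel with one leg. For two fermion legs, $v_\nu=0$ if $\iota=0$, and $\fd<0$ if $\iota=1$. For one or two boson legs, $\fd=2-\eps_n$. When $\fd<0$ there is no counter-term, and we integrate from $\Lambda$. When $\fd>0$, that is for $n\leq2/\eps$, the flow of $v_\nu$ does not involve the counter-terms of order $n$. We choose them so that $v_1=0$, and integrate from $1$.

For the last claim, Step II without the outer $\cQ_\nu$ gives $\|\dot V^{n,b,f,\iota}_\nu\|_\nu\leq C(\Lambda/\nu)^2\nu^\fd$ for kernels with two legs. Since $\fd<2$ and $|r_n|\leq C\Lambda^{2-\eps_n}$, we can integrate from $\Lambda$.
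\end{proof}

Multiplying \eqref{power} by the sizes of the fields, we obtain
\begin{equation}\label{size}
\tn{V_\mu^{n,b,f}}_\mu\,h_\mu^b\,\ff_\mu^f\leq C\mu^{4-\theta(n+1)/2-(\eps-\theta)(n-b)} .
\end{equation}
The leading terms are those with $b=n$. They come from graphs without internal boson lines. With $S_>=S-S_\mu$ and $A=\lambda\phi\Gamma$, their sum is the formal series
\begin{equation}\label{lead}
\tfrac12\int\xi^TA(1+S_>A)^{-1}\xi-\tfrac12\Tr\log(1+S_>A)+\int\bigl(\lambda c_1\phi+\tfrac12\lambda^2r_2\phi^2\bigr).
\end{equation}
Put $\rho_k(y)=y(k^2+y^2)^{-1/2}$, and let $dk$ include the factor $(2\pi)^{-3}$. From \eqref{lead} and \eqref{traceG} we find
\begin{equation}\label{c1r2}
c_1=2\int(1-\sigma_1)w\,\rho_k(m)\,dk,\qquad r_2=2\int(1-\sigma_1)^2w^2\rho_k'(m)\,dk .
\end{equation}
Since $|c_n|+|r_n|\leq C\Lambda^{2-\eps_n}$, it follows that for large $\Lambda$,
\begin{equation}\label{rasym}
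C^{-1}\Lambda^{2-2\eps}\leq r_\Lambda\leq C\Lambda^{2-2\eps},\qquad|c_\Lambda|\leq C\Lambda^{2-\eps}.
\end{equation}

A kernel on $\RR^4$ defines a functional of the periodic fields, by integrating one leg over $\TT$ and the others over $\RR^4$. We always use the kernels above in this way. The resulting functionals satisfy \eqref{flow}, with the non-periodized covariance in the first term.

\section{Estimating the Remainder}\label{Sec-Rem}

Fix a smooth odd function $\vartheta$ with $0\leq\vartheta'\leq1$, $\vartheta(a)=a$ for $|a|\leq1$ and $\vartheta'(a)=0$ for $|a|\geq2$. The truncated field $\bar\phi_\mu=h_\mu\vartheta(\phi_\mu/h_\mu)$ satisfies
\[
|\bar\phi_\mu|\leq\min(|\phi_\mu|,2h_\mu),\qquad|\phi_\mu-\bar\phi_\mu|\leq(|\phi_\mu|-h_\mu)_+ .
\]
Let $V_\mu^{\leq N}$ be the sum of the terms of order at most $N$. The \emph{effective force} is
\[
F_\mu=(\nabla V_\mu^{\leq N})(\bar\phi_\mu,\xi_\mu).
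\]

We say that an observable has \emph{size} at most $t$ if it is an integral, against a measure of total variation at most $t$, of products $PX$. Here $P$ is a bosonic function with $|P|\leq1$ and $X$ is a normalized monomial with $|X|\leq2N+4$, both of the scale under consideration. Put $\fu_{\mu,\rb}=\mu^3$ and $\fu_{\mu,\rf}=\mu^4/\ff_\mu$. By \eqref{size}, the kernel $V_\mu^{n,b,f}$ contributes to $\cQ_\mu F_{\mu,\rb}(x)$ and $\cQ_\mu F_{\mu,\rf}(x)$ terms of size at most
\begin{equation}\label{forcesize}
C\mu^{-\theta(n-1)/2-(\eps-\theta)(n-b)}\quad\text{times}\quad\mu^{-\eps}\fu_{\mu,\rb}\quad\text{and}\quad\mu^{-\theta}\fu_{\mu,\rf},\quad\text{respectively}.
\end{equation}

\begin{Prop}\label{prop-rem}
Let $p\geq4$, $N\geq2p/\theta$ and $1\leq z\leq2$. Suppose that $\fq(\nu,z,h_\nu/2)\leq C_1\nu^{-p}$ for all $\nu\geq\mu$. Let $P$ be a bosonic function with $|P|\leq1$ and $X$ a normalized monomial, both of scale $\mu$. Then
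\begin{equation}\label{rem}
\bigl|\bigl\langle PX\,\cQ_\mu(J-F_\mu)_i(x)\bigr\rangle\bigr|\leq Cz^{|X|}\,\fu_{\mu,i}\,\mu^{-p}.
\end{equation}
If $\mu\leq\Lambda$, the same bound holds without $\cQ_\mu$, with an additional factor $\Lambda^2$ on the right.
\end{Prop}

\begin{proof}
Let $R_\nu$ be the supremum of $z^{-|X|}\fu_{\nu,i}^{-1}|\ev{PX\cQ_\nu(J-F_\nu)_i(x)}|$ over $i$, $x$ and all $P,X$ of scale $\nu$ as in the statement. By \eqref{crude}, it is bounded for fixed $\Lambda,\beta,L$. For $\nu\geq\Lambda$, the components of $J-F_\nu$ are $r_\Lambda(\phi-\bar\phi_\nu)$ and $\lambda(\phi-\bar\phi_\nu)\Gamma\xi$. The hypothesis and \eqref{rasym} give the claim at such scales, even without $\cQ_\nu$.

For $\mu\leq\nu\leq\Lambda$, equation \eqref{Ito} gives
\begin{equation}\label{remflow}
\nu\partial_\nu\ev{PXF_\nu}=\bigl\langle PX\bigl(\mathcal E_\nu-F_\nu'[\dot\cC_\nu(J-F_\nu)]\bigr)\bigr\rangle,\qquad
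\mathcal E_\nu=\dot F_\nu+\Delta_{\dot\cC_\nu^\per}F_\nu-F_\nu'[\dot\cC_\nu F_\nu].
\end{equation}
By Lemma~\ref{lem-cov}, the operator $\dot\cC_\nu\cQ_\nu^{-1}$ turns the sizes $\fu_{\nu,\rb}$ and $\fu_{\nu,\rf}$ into $C\nu\leq Ch_\nu$ and $C\ff_\nu$. These are the sizes of the fields that are replaced in $F'_\nu$. Apply $\cQ_\nu$ to \eqref{remflow}, and measure in units of $z^{|X|}\fu_{\nu,i}$. By \eqref{forcesize}, the term containing $J-F_\nu$ is then at most $C\nu^{-\theta}R_\nu$.

The gradient of \eqref{flow} cancels most of $\mathcal E_\nu$. Three kinds of terms remain.
\begin{itemize}
\item Terms of order larger than $N$ in $F_\nu'[\dot\cC_\nu F_\nu]$. They are at most $C\nu^{-\theta N/2}$ by \eqref{forcesize}.
\item Terms containing $\dot\cC_\nu^\per-\dot\cC_\nu$. They are at most $C\nu^{-p}$ by Lemma~\ref{lem-cov}, with $M\geq p$.
\item Terms caused by the truncation. Each is a term as in \eqref{flow}, multiplied by $\vartheta'-1$ or $\vartheta'\vartheta'-1$, or a term of $F_\nu$ in which a factor $\bar\phi_\nu(y)$ is replaced by a multiple of $\bar\phi_\nu-\phi_\nu\vartheta'$ or by $\frac12\dot B_\nu^\per(0)h_\nu^{-1}\vartheta''$. The replacements are bounded by $Ch_\nu$. All these terms vanish unless $|\phi_\nu(y)|>h_\nu$ at one of their legs. By \eqref{capeq} they are at most $C\fq(\nu,z,h_\nu/2)$.
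\end{itemize}
Now integrate \eqref{remflow} from $\mu$ to $\Lambda$. The kernel of $\cQ_\mu\cQ_\nu^{-1}$ is a probability measure, and $\fu_{\nu,i}\leq(\nu/\mu)^3\fu_{\mu,i}$. Hence
\[
\mu^3R_\mu\leq C\mu^{3-p}+C\int_\mu^\Lambda\nu^{-\theta}\,\nu^3R_\nu\,\frac{d\nu}\nu .
\]
The same inequality holds at all larger scales. Since $\int_1^\infty\nu^{-1-\theta}d\nu<\infty$, Gronwall's lemma gives \eqref{rem}.

For the last claim, integrate \eqref{remflow} without applying $\cQ_\nu$, and insert the bound on $R_\nu$. Only the outer kernel with two legs is affected, and by Proposition~\ref{prop-power} it costs a factor $\Lambda^2$.
\end{proof}

\section{Large Field Estimates}\label{Sec-Large}

The goal of this section is to verify the hypothesis of Proposition~\ref{prop-rem}. Put $z_\mu=1+1/\log\mu$.

\begin{Th}\label{LargeTh}
For every $p\geq2/\theta$ there is a $\mu_0$, independent of $\Lambda$, $\beta$ and $L$, such that
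\begin{equation}\label{IH}
\fq(\mu,z_\mu,h_\mu/2)\leq\mu^{-p}\qquad\text{for all }\mu\geq\mu_0 .
\end{equation}
\end{Th}

\subsection{Scales above the cutoff}

\begin{lem}\label{lem-start}
For every $n$ we have $\Cp_{\Lambda,1}(\phi(x)^{2n})\leq C_n\Lambda^{2n(1+\eps)}$. Consequently, \eqref{IH} holds for large $\mu$ with $\mu^{1-\theta}\geq\Lambda$.
\end{lem}

\begin{proof}
Write $r=r_\Lambda$, $G=(-\Delta+m_\rb^2+r)^{-1}$ and
\[
B^r=(1+rB)^{-1}B=\chi_\Lambda^2\,G\,\bigl(1-rG(1-\chi_\Lambda^2)\bigr)^{-1}.
\]
We have $\|rG\|_{L^1}\leq1$ and $\|r\nabla G\|_{L^1}\leq C\sqrt r$. Hence $\|rG(1-\chi_\Lambda^2)\|_{L^1}\leq C\sqrt r/\Lambda\leq\frac12$, and $\|B^r\|_{L^1}\leq C/r$. Applying $(1+rB)^{-1}$ to \eqref{DS} gives
\[
\ev{\phi^{2n}X}=(2n-1)(B^r)^\per(0)\ev{\phi^{2n-2}X}-\bigl\langle\phi^{2n-1}X\,B^r\bigl(c_\Lambda+\tfrac\lambda2\xi^T\Gamma\xi\bigr)\bigr\rangle .
\]
Let $y=\Cp_{\Lambda,1}(\phi^{2n})^{1/2n}$, which is finite. By \eqref{rasym} and H\"older's inequality, $y^{2n}\leq Cn\Lambda^2y^{2n-2}+C\Lambda^{1+\eps}y^{2n-1}$. This proves the first claim. If $\mu^{1-\theta}\geq\Lambda$, then $\Lambda^{1+\eps}\leq h_\mu\mu^{-\theta\eps}$, and the second claim follows by taking $n$ large.
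\end{proof}

\subsection{The effective field equation}\label{subsec-eff}

In this subsection $\mu$ is large, $\Lambda\geq\mu^{1-2\theta}$, and \eqref{IH} is assumed at all scales $\nu\geq\mu$. We fix $N\geq2p/\theta$ and $z\in[z_\mu,2]$, so that Proposition~\ref{prop-rem} applies. We drop the index $\mu$ from $\phi_\mu,\bar\phi_\mu,\xi_\mu,h_\mu,\ff_\mu$ and $\cQ_\mu$. The symbol $J$ still denotes the bare force. Put
\[
h'=\mu^{-2\theta}h,\qquad\ell=\mu^{-1+\eps/2},\qquad K=\bigl(1+\ell^2(-\Delta+m_\rb^2)\bigr)^{-1},\qquad\widetilde K=K\sigma_\mu\chi_\Lambda^2 .
\]
The kernel of $K$ is non-negative with integral at most $1$, and $(1-K)B_\mu=\ell^2\widetilde K$. So \eqref{DS} gives
\begin{equation}\label{DSK}
\bigl\langle(\phi-K\phi+\ell^2\widetilde KJ_\rb)(x)\,P\bigr\rangle=\ev{\partial P},
\end{equation}
where $\partial$ differentiates with respect to $\phi$ in the direction $\ell^2\widetilde K^\per(x-\cdot)$. This function is bounded by $C\mu^2$.

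Fix $s\geq h'$ and a smooth, even, convex function $\Psi$, with $\Psi=0$ on $[-s,s]$, $\Psi'=1$ on $[2s,\infty)$ and $\Psi''\leq C/s$. Fix a point $x_0$ and set
\[
\Upsilon=\Psi'(\phi(x_0)),\qquad\fp=\fq(\mu,z,s/2)+\mu^{1-p}.
\]
The function $\Upsilon$ and its derivative vanish outside the event $|\phi(x_0)|\geq s$, whose capacity is at most $\fp$. For an observable $Y$ we write $Y=\cO(t)$ if
\[
|\ev{\Upsilon PX\,Y}|\leq C\,t\,z^{|X|}\,\fp
\]
for all bosonic functions $P$ with $|P|\leq1$ and all normalized monomials $X$, both of scale $\mu$. An observable of size $t$ is $\cO(t)$, and its product with an $\cO(t')$ is $\cO(tt')$. The induction hypothesis, \eqref{rem} and \eqref{forcesize} give
\begin{equation}\label{Obasic}
\phi-\bar\phi=\cO(h/\mu),\qquad\cQ(J-F_\mu)_i=\cO(\fu_{\mu,i}/\mu),\qquad\cQ J_\rb=\cO(\mu^{3-\eps}).
\end{equation}

We first show that the boson field is almost constant on the length scale $1/\mu$.

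\begin{lem}\label{lem-slow}
$\bar\phi(y)-\bar\phi(x)=\cO\bigl(h\mu^{-\eps/2}(1+\mu|x-y|)\bigr)$.
\end{lem}

\begin{proof}
Let $Y=(\phi-K\phi)(x)$, and use \eqref{DSK} with $P=|\Upsilon|\tanh(Y/\mu)X$. The right-hand side is at most $C\mu^2(s^{-1}+\mu^{-1})z^{|X|}\fp$. By \eqref{Obasic} and Lemma~\ref{lem-K},
\[
\ell^2\widetilde KJ_\rb=\ell^2(\widetilde K\cQ^{-1})\cQ J_\rb=\cO(\ell^2\mu^{3-\eps})=\cO(\mu).
\]
Since $|Y|\leq Y\tanh(Y/\mu)+\mu$, we get $\Cp_{\mu,z}(\Upsilon Y)\leq C\mu\fp$. Together with \eqref{Obasic}, this shows that $\bar\phi-K\bar\phi=\cO(\mu)$ at every point. Finally $|\nabla K\bar\phi|\leq Ch/\ell=Ch\mu^{1-\eps/2}$, and $\mu\leq h\mu^{-\eps/2}$.
\end{proof}

The force that the Dirac sea exerts on a constant field $a$ is, to leading order,
\[
u(a)=2\lambda^2a\int w^2\Bigl(\frac1{|k|}-\frac1{\sqrt{k^2+\lambda^2a^2w^2}}\Bigr)dk .
\]

\begin{lem}\label{lem-u}
For $0<|a|\leq2h$ we have $0\leq\ell^2u(a)/a\leq1$. If also $|a|\geq h'$, then $\ell^2u(a)/a\geq\mathfrak c$, where $\mathfrak c=C^{-1}\mu^{-\eps-6\theta}$.
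\end{lem}

\begin{proof}
The bracket lies between $0$ and $\min(|k|^{-1},Ch^2w^2|k|^{-3})$. Splitting the integral at $|k|=\mu$ gives $u(a)/a\leq C\mu^{2-2\eps}$, so $\ell^2u(a)/a\leq C\mu^{-\eps}$.

Let $k_*=\mu^{1-3\theta}$. For $k_*/2\leq|k|\leq k_*$ and large $\mu$ we have $\chi_\Lambda=1$. There we also have $|\lambda|h'w\geq|k|$, because $h'=\mu^{3\theta\eps}k_*^{1+\eps}$. This shell contributes at least $C^{-1}k_*^{2-2\eps}$ to $u(a)/a$.
\end{proof}

\begin{Prop}[Effective field equation]\label{prop-eff}
For all normalized monomials $X$ of scale $\mu$,
\[
\Bigl|\Bigl\langle\Upsilon X\Bigl(\phi-K\bigl(\bar\phi-\ell^2u(\bar\phi)\bigr)\Bigr)(x_0)\Bigr\rangle\Bigr|\leq C\mu^{1-\gamma}\,(1+|X|)\,z^{|X|}\,\fp .
\]
\end{Prop}

\begin{proof}
\emph{Step I:} Freezing the boson field. Fix a point $x$, and put
\[
a=\bar\phi(x),\qquad A=\lambda a\Gamma,\qquad T_a=(1+S_>A)^{-1},\qquad\tilde\xi=T_a\xi,\qquad G_a^>=T_aS_> .
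\]
The operators $T_a$ and $G_a^>$ are convolutions, in which $a$ is a constant. All our bounds on such kernels come from majorants that do not depend on $a\in[-2h,2h]$. The randomness of $a$ can therefore be absorbed in the bosonic function $P$. The gradient of \eqref{lead} at the constant field $a$ has the fermion component $A\tilde\xi$. Its boson component at $x$ is
\[
\mathsf J(x)=\tfrac\lambda2\tilde\xi(x)^T\Gamma\tilde\xi(x)-\tfrac\lambda2\tr\Gamma G_a^>(0)+\lambda c_1+\lambda^2r_2a .
\]
We regard $\mathsf J$ as a function of $x$, with $a=\bar\phi(x)$ at each point. We claim that
\begin{align}
\cQ J_\rb&=\cQ\mathsf J+\cO(\mu^{3-3\eps/2}),\label{frozenb}\\
\cQ J_\rf(y)&=(\cQ A\tilde\xi)(y)+\cO\bigl(\mu^{4-\eps/2}\,\ff^{-1}(1+\mu|x-y|)\bigr).\label{frozenf}
\end{align}

By \eqref{Obasic} we may replace $J$ by $F_\mu$, and by \eqref{forcesize} we may drop the terms with $b<n$. In the other terms we replace the boson fields by $a$ one at a time, using Lemma~\ref{lem-slow} and the weights in the kernel norms. For \eqref{frozenb} we do this before applying $\cQ$, except for the kernel $W$ with two legs. If $v$ is its integral, then both $(\cQ W\bar\phi)(x)$ and $v(\cQ\bar\phi)(x)$ equal $v\bar\phi(x)$ up to the allowed error.

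It remains to restore the orders above $N$. They are at most $C\mu^{-\theta(N-1)}$ in the units of \eqref{forcesize}. Indeed, $\|S_>A\|_\mu\leq C\mu^{-\theta}$ by Lemma~\ref{lem-cov}, and integration in momentum space gives $|((S_>A)^jS_>)(0)|\leq C^j\mu^{3-\eps-j\theta}$ for $j\geq4$. This proves the claim. The same bounds show that $\tilde\xi(x)$ has size $C\ff$ and $\mathsf J(x)$ has size $C\mu^{3-\eps}$.

\emph{Step II:} Solving the Dirac equation. Put $\kappa=\mu^{1-\gamma}$, $\Pi=1-\sigma_\kappa$ and
\[
G_a=(1+SA)^{-1}S,\qquad\cN_a=\Pi(1+SA)^{-1}=\Pi-\Pi G_aA .
\]
In this step $\|\cdot\|$ is the total variation of a majorant, with the weight $1+\kappa|y|$. By Lemma~\ref{lem-G}, $\|\cN_a\|\leq C\mu^{12\gamma}$. Moreover $\cN_aS_\mu=\cN_a(S_\mu-S_{\kappa/2})$. Lemmas~\ref{lem-cov} and~\ref{lem-Q} give $\|(S_\mu-S_{\kappa/2})\cQ^{-1}\|\leq C\kappa^{-1-\eps}$, so $\|\cN_aS_\mu\cQ^{-1}\|\leq C\mu^{-1-\eps+14\gamma}$.

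Since $S=S_\mu+S_>$, we have $(1+SA)\tilde\xi=\xi+S_\mu A\tilde\xi$. Apply $\cN_a$, and use \eqref{frozenf} together with $1+\mu|y|\leq\mu^\gamma(1+\kappa|y|)$. We get
\[
(\Pi\tilde\xi)(x)=\bigl(\cN_a(\xi+S_\mu J_\rf)\bigr)(x)+\cO(\ff\mu^{15\gamma-\eps/2}).
\]
The remaining part $\sigma_\kappa\tilde\xi=\sigma_\kappa\xi$ has size $\ff_\kappa\leq\ff\mu^{-\gamma}$. Therefore
\begin{equation}\label{bilinear}
\tilde\xi(x)^T\Gamma\tilde\xi(x)=\bigl(\cN_a(\xi+S_\mu J_\rf)\bigr)(x)^T\,\Gamma\tilde\xi(x)+\cO(\mu^{3-\eps-\gamma}).
\end{equation}

\emph{Step III:} The contractions. Multiply the main term in \eqref{bilinear} by $\Upsilon X$, integrate against $K(x_0-x)$ and use \eqref{DS}. The field $\cN_a\xi$ is contracted either with a factor of $X$ or with $\tilde\xi(x)$.

The covariance of $\xi(\tau,\cdot)$ with a normalized field is bounded in $L^2(\TT_L^3)$, uniformly in $\tau$, because $\|S^\per(\tau,k)\|\leq w(k)\leq C$. By Lemma~\ref{lem-K}, the contractions with $X$ therefore contribute at most
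\[
C|X|\,\mu^{12\gamma}\ell^{-3/2}\,\ff\,z^{|X|}\fp\leq C|X|\,\mu^{3-\eps+12\gamma-\eps/4}z^{|X|}\fp\leq C|X|\,\mu^{3-\eps-\gamma}z^{|X|}\fp .
\]

The operators $S_>$, $A$ and $\Gamma$ are antisymmetric, so the transpose of $T_a$ is $(1+AS_>)^{-1}$. Writing $S_\mu=S(1+AS_>)-(1+SA)S_>$, we find
\[
\cN_aS_\mu(1+AS_>)^{-1}=\Pi(G_a-G_a^>)=\Pi G_a-G_a^> .
\]
Hence the contraction with $\tilde\xi(x)$ equals $-\tr\Gamma(\Pi G_a-G_a^>)^\per(0)$. By Lemma~\ref{lem-G}, removing the periodization costs $O(1)$. The terms with $G_a^>$ in $\mathsf J$ now cancel. Thus
\begin{equation}\label{JtoU}
\bigl|\bigl\langle\Upsilon X\,K\bigl(\mathsf J-U(\bar\phi)\bigr)(x_0)\bigr\rangle\bigr|\leq C\mu^{3-\eps-\gamma}(1+|X|)z^{|X|}\fp,
\end{equation}
where $U(a)=-\frac\lambda2\tr\Gamma(\Pi G_a)(0)+\lambda c_1+\lambda^2r_2a$.

\emph{Step IV:} Conclusion. With $y=\lambda aw$, equations \eqref{traceG} and \eqref{c1r2} give
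\[
U(a)=-2\lambda\int\Pi\,w\,\bigl(\rho_k(m+y)-\rho_k(m)-y\rho_k'(m)\bigr)dk+O(\kappa^2+h\kappa^{2-2\eps}).
\]
Since $|\rho_k'''|\leq C|k|^{-3}$, setting $m=0$ in the bracket costs $O(h^2)$. Removing $\Pi$ then costs $O(h\kappa^{2-2\eps})$ and produces $u(a)$. As $\eps\leq\frac14$, we obtain $U(a)=u(a)+O(\mu^{3-\eps-\gamma})$.

By \eqref{frozenb} and Lemma~\ref{lem-K}, $\widetilde KJ_\rb=K\mathsf J+\cO(\mu^{3-\eps-\gamma})$. Insert this and \eqref{JtoU} in \eqref{DSK}, with $x=x_0$ and $P=\Upsilon X$, and recall that $\ell^2\mu^{3-\eps}=\mu$. The right-hand side of \eqref{DSK} is at most $C(\mu^2/h')z^{|X|}\fp$, and $K\phi=K\bar\phi+\cO(h/\mu)$. Both $\mu^2/h'$ and $h/\mu$ are smaller than $\mu^{1-\gamma}$.
\end{proof}

\subsection{Descent through the scales}

\begin{proof}[Proof of Theorem~\ref{LargeTh}]
Let $\mu$ be large and assume \eqref{IH} at all scales $\nu\geq\mu$. We prove it at $\mu'=\mu^{1-\theta}$. By Lemma~\ref{lem-start} the assumption holds for sufficiently large $\mu$, depending on $\Lambda$, so finitely many repetitions give the theorem. If $\Lambda\leq(\mu')^{1-\theta}$, then Lemma~\ref{lem-start} applies at $\mu'$. Otherwise $\Lambda\geq\mu^{1-2\theta}$, and we are in the setting of Subsection~\ref{subsec-eff}.

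\emph{Step I:} Raising the threshold. By Lemma~\ref{lem-u}, the function $\bar\phi-\ell^2u(\bar\phi)$ is at each point bounded in modulus by $h'$ or by $(1-\mathfrak c)|\phi|$. Hence $\Psi(\bar\phi-\ell^2u(\bar\phi))\leq(1-\mathfrak c)\Psi(\phi)$. Convexity and Jensen's inequality give
\[
\Upsilon\cdot\Bigl(\phi-K\bigl(\bar\phi-\ell^2u(\bar\phi)\bigr)\Bigr)(x_0)\geq\Psi(\phi(x_0))-(1-\mathfrak c)\bigl(K\Psi(\phi)\bigr)(x_0).
\]
Let $z<z'\leq2$, so that $(1+n)z^n\leq C(z'-z)^{-1}(z')^n$. Integrate against $\PP_Y$, use Proposition~\ref{prop-eff} with $X=X_Y$, divide by $(z')^{|X_Y|}$ and take the supremum over $Y$. By translation invariance,
\[
\mathfrak c\,\Cp_{\mu,z'}\bigl(\Psi(\phi(x_0))\bigr)\leq C(z'-z)^{-1}\mu^{1-\gamma}\fp .
\]
Now $\Psi(a)\geq(|a|-2s)_+$ and $\mathfrak cs\geq\mathfrak ch'\geq C^{-1}\mu^{1-9\theta}$. Since $\gamma=20\theta$,
\begin{equation}\label{DG}
\fq(\mu,z',2s)\leq\frac{C\mu^{-11\theta}}{z'-z}\bigl(\fq(\mu,z,s/2)+\mu^{1-p}\bigr).
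\end{equation}

\emph{Step II:} Iteration. The induction hypothesis gives $\fq(\mu,z_\mu,h'/2)\leq2\mu^{2\theta}$. Fix an integer $j\geq p/\theta$, and divide $[z_\mu,z_{\mu'}]$ into $j$ equal parts. Each has length at least $\theta/(j\log\mu)$. Applying \eqref{DG} $j$ times, we obtain
\[
\fq(\mu,z_{\mu'},s_*)\leq\mu^{1-p},\qquad s_*=4^jh'/2 .
\]

\emph{Step III:} Lowering the scale. We have $s_*/h_{\mu'}\leq C\mu^{-\theta/2}$. Let $\check\sigma$ be the kernel of $\sigma_{\mu'}$. By \eqref{noise}, for large $\mu$,
\[
\Bigl(\frac{2|\phi_{\mu'}|}{h_{\mu'}}-1\Bigr)_+\leq|\check\sigma|*\Bigl(\frac{|\phi_\mu|}{s_*}-1\Bigr)_++\Bigl(\frac{2|\zeta|}{h_{\mu'}}-\frac12\Bigr)_+ ,
\]
where $\zeta$ has variance at most $C(\mu')^2$. Therefore
\[
\fq(\mu',z_{\mu'},h_{\mu'}/2)\leq C\mu^{1-p}+C\exp\bigl(-(\mu')^\eps\bigr).
\]
This is at most $(\mu')^{-p}$ for large $\mu$, because $p\theta\geq2$.
\end{proof}

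\begin{Cor}\label{cor-moments}
For all $n$, $p$ and $\mu\geq1$,
\[
\Cp_{\mu,2}\bigl(|\phi_\mu(x)|^n\bigr)\leq Ch_\mu^n,\qquad\Cp_{\mu,2}\bigl(|\phi_\mu(x)|^n\one_{|\phi_\mu(x)|>h_\mu}\bigr)\leq C\mu^{-p}.
\]
The conclusions of Proposition~\ref{prop-rem} hold with $z=2$, for all $\mu\geq1$, $p\geq4$ and $N\geq2p/\theta$.
\end{Cor}

\begin{proof}
Theorem~\ref{LargeTh} and \eqref{noise} show that the event $|\phi_\mu(x)|>C_2h_\nu$ has $\Cp_{\mu,2}$ at most $C_p\nu^{-p}$, for all $\nu\geq2\mu$ and all $p$. Here $C_2$ depends only on $\sigma$. This gives the first bound. The second follows from the first, Theorem~\ref{LargeTh} and H\"older's inequality. The hypothesis of Proposition~\ref{prop-rem} follows from Theorem~\ref{LargeTh} for $\nu\geq\mu_0$, and from the first bound for $\nu\leq\mu_0$.
\end{proof}

\section{Varying the Cutoff}\label{Sec-Cutoff}

In this section $\beta$ and $L$ are fixed, and constants may depend on them. Let $\chi^t=(1-t)\chi^0+t\chi^1$, $0\leq t\leq1$, interpolate between two cutoff functions. The covariance and the counter-terms now depend on $t$. Fix an observable $\Omega$ that is a product of factors $e^{i\phi(\tau,g)}$ and $\xi_j(\tau,g)$, at given times and with given real trigonometric polynomials $g$.

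\begin{Prop}\label{prop-Cauchy}
There are a $\delta>0$ and real numbers $e_\Lambda(t)$, independent of $\beta$ and $\Omega$, such that for large $\Lambda$,
\[
|\partial_t\log Z+\beta e_\Lambda(t)|\leq C\Lambda^{-\delta},\qquad|\partial_t\ev\Omega|\leq C\Lambda^{-\delta}.
\]
\end{Prop}

The covariance $\partial_t\cC$ is supported at momenta of order $\Lambda$, so it does not act on $\Omega$. Differentiating the Gaussian expectation gives
\begin{equation}\label{insertion}
\partial_t\bigl(Z\ev\Omega\bigr)=-Z\ev{\Omega I},\qquad I=\partial_tV+\Delta_{\partial_t\cC^\per}V-\tfrac12V'[\partial_t\cC\,\nabla V].
\end{equation}
Let $I_\Lambda$ be $I$ without the periodization. For $\mu\leq\Lambda$, define the formal series $I_\mu$, modulo constants, by the linearized flow equation
\begin{equation}\label{linflow}
\dot I_\mu=-\Delta_{\dot\cC_\mu}I_\mu+I_\mu'[\dot\cC_\mu\nabla V_\mu].
\end{equation}

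\begin{lem}\label{lem-I}
There is an $\eta'\in(0,1)$ such that the kernels of $I_\mu$ satisfy the restrictions and bounds of Proposition~\ref{prop-power}, with an additional factor $(\mu/\Lambda)^{\eta'}$.
\end{lem}

\begin{proof}
Equation \eqref{linflow} says that $I_\mu e^{-V_\mu}=\exp(\Delta_{\cC-\cC_\mu})(I_\Lambda e^{-V})$. Since $\partial_t\cC_1=0$, the right-hand side at $\mu=1$ is $-\partial_te^{-V_1}$. Thus $I_1=\partial_tV_1$, and the kernels $I_1^{n,1,0}$ and $I_1^{n,2,0}$ have integral zero for $n\leq2/\eps$.

Choose $\eta'$ so small that the strict inequalities $\fd<0$ and $\fd<d$, wherever they were used in the proof of Proposition~\ref{prop-power}, remain true for $\fd+\eta'$. This is possible because only finitely many kernels have $\fd\geq-1$. Now repeat that proof. The symmetries are the same, and the flow is linear in $I_\nu$, so Step II gives the bound $C\nu^\fd(\nu/\Lambda)^{\eta'}$.

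In Step III, the quantities integrated from scale $1$ vanish there, as we just saw. Those integrated from scale $\Lambda$ have boundary values that come from the last two terms of $I$. These are at most $C\Lambda^\fd$, by Proposition~\ref{prop-power} and Lemma~\ref{lem-cov}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-Cauchy}]
Put $\delta=\eta'/20$ and $\mu=\Lambda^\delta$. By \eqref{insertion}, it suffices to show that
\begin{equation}\label{goal}
\ev{\Omega I}=\beta e\,\ev\Omega+O(\Lambda^{-\delta}),
\end{equation}
with $e$ independent of $\beta$ and $\Omega$. Indeed, the case $\Omega=1$ then gives the first claim with $e_\Lambda(t)=\operatorname{Re}e$, and the second follows by subtraction. Choose $N$ and $M$ so large that $\mu^{-\theta N/2}$ and $\mu^{-M}$ are at most $\Lambda^{-10}$.

\emph{Step I:} Replacing the bare force. Let $\mu\leq\nu\leq\Lambda$, and let $P$ be the product of $\Omega$ and at most $N+2$ fields $\Phi_\nu$. Given $j$, we claim that for $N'\geq N$ large enough,
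\begin{equation}\label{replace}
\bigl\langle P\,\bigl(J-\nabla V_\nu^{\leq N'}(\Phi_\nu)\bigr)(x)\bigr\rangle=O(\Lambda^{-j}).
\end{equation}
By Corollary~\ref{cor-moments}, we may replace $\nabla V_\nu^{\leq N'}(\Phi_\nu)$ by the effective force of order $N'$. The event that a boson field in $P$ exceeds $\Lambda^2$ contributes less than any power of $\Lambda^{-1}$, by Lemma~\ref{lem-start}, \eqref{noise} and H\"older's inequality. Outside this event, $P$ is a bosonic function bounded by $C\Lambda^{2N+4}$ times a normalized monomial. The last claim of Proposition~\ref{prop-rem}, with $p$ and $N'$ large, gives \eqref{replace}. We fix $j=20$ and such an $N'$.

\emph{Step II:} Flowing down to scale $\mu$. Apply \eqref{Ito} to $\ev{\Omega\,I_\nu^{\leq N}(\Phi_\nu)}$, and use \eqref{replace} and \eqref{linflow}. The terms of order larger than $N$ and the periodization errors are $O(\Lambda^{-4})$. This follows from \eqref{size}, Corollary~\ref{cor-moments} and Lemma~\ref{lem-cov}, since passing from $\tn{\cdot}_\nu$ to $\|\cdot\|_\nu$ costs at most $\Lambda^2$. What remains is the constant that was dropped in \eqref{linflow}, multiplied by $\ev\Omega$. This constant is $\beta L^3$ times a number computed on $\RR^4$. The same applies to the difference between $I$ and $I_\Lambda^{\leq N}$. After integration over $\nu$, we see that it suffices to prove \eqref{goal} with $I$ replaced by $I_\mu^{\leq N}(\Phi_\mu)$.

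By Lemma~\ref{lem-I} and Corollary~\ref{cor-moments}, the kernels that do not have two legs contribute $O(\mu^4(\mu/\Lambda)^{\eta'})=O(\Lambda^{-\delta})$.

\emph{Step III:} The quadratic part. It has the form $\int\Phi_\mu^TW\Phi_\mu$, with
\[
\tn W_\mu\leq C\mu^2(\mu/\Lambda)^{\eta'},\qquad\|W\|_\mu\leq C\Lambda^2 .
\]
It is a sum over the $O(\mu^3)$ spatial modes with $|k|\leq2\mu$. Fix $k$. All kernels are then matrix-valued measures in time, and we use the weight $(1+\mu|\tau|)^M$ in their norms.

Let $\Theta$ be the multiplier $1-\sigma(p_0/\mu)$ in the frequency $p_0$, and put $\widetilde\cC=\Theta\cC_\mu$. The symbol of $\widetilde\cC$ is smooth on the scale $\mu$. It is of order $-2$ for the boson. For the fermions it differs from a multiple of $(ip_0+\mu)^{-1}$ by a symbol of order $-2$. Together with the free equations of motion, this gives
\[
|\widetilde\cC(\tau)|\leq C(1+\mu|\tau|)^{-M},\qquad\|\cQ_\mu^{-1}\widetilde\cC\|\leq C\mu^{-d},\qquad\|\cQ_\mu^{-1}(1-\Theta)\|\leq C .
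\]
Let $V^{(2)}\Phi_\mu$ be the linear part of $\nabla V_\mu^{\leq N'}(\Phi_\mu)$. By \eqref{power}, $\|\widetilde\cC V^{(2)}\|\leq C\mu^{-\eps/2}$. So $\mathcal M=(1+\widetilde\cC V^{(2)})^{-1}$ has bounded norm, and
\[
\Phi_\mu=\mathcal M\Bigl((1-\Theta)\Phi_\mu-\widetilde\cC\bigl(J-V^{(2)}\Phi_\mu\bigr)+\Theta\bigl(\Phi_\mu+\cC_\mu J\bigr)\Bigr).
\]
Insert this for the second field in $\int\Phi_\mu^TW\Phi_\mu$.

The operator $\cQ_\mu$ commutes with $\mathcal M$, so $W\mathcal M(1-\Theta)$ and $W\mathcal M\widetilde\cC$ have norm at most $C\tn W_\mu$. By \eqref{replace}, we may replace $J-V^{(2)}\Phi_\mu$ by a polynomial with no linear term, whose kernels are controlled by \eqref{size}. After summation over $k$, the first two terms are therefore $O(\mu^8\tn W_\mu)=O(\Lambda^{-\delta})$.

In the third term we use \eqref{DS}. The contractions with $\Omega$ contain $W\mathcal M\widetilde\cC$ integrated against $\Phi_\mu$, and obey the same bound. The contraction with the first field gives
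\[
\pm\beta\,\ev\Omega\sum_k\sum_{n\in\mathbb Z}(\pm1)^n\tr\bigl(W\mathcal M\widetilde\cC\bigr)(n\beta,k),
\]
with the lower signs for the fermions. The terms with $n\neq0$ add up to $O(\mu^{3-M}\Lambda^2)$. The term with $n=0$ has the form required in \eqref{goal}.
\end{proof}

\begin{Cor}\label{cor-conv}
There are real numbers $\widetilde E_\Lambda$ such that $\Tr e^{-\beta(H_\Lambda-\widetilde E_\Lambda)}$ has a limit in $(0,\infty)$ as $\Lambda\to\infty$, for every $\beta>0$. The expectations $\ev\Omega$ converge as well. None of these limits depends on $\chi$.
\end{Cor}

\begin{proof}
Fix a reference function $\chi^1$. For $2^{j-1}\leq\Lambda\leq2^j$, the multiplier $\chi_\Lambda$ is a cutoff at scale $2^j$ whose cutoff function lies in a fixed bounded family. The counter-terms depend only on the multiplier. So Proposition~\ref{prop-Cauchy} compares $\chi_\Lambda$ with $\chi^1_{2^j}$, with an error $O(2^{-j\delta})$. In particular it compares $\chi^1_{2^{j-1}}$ with $\chi^1_{2^j}$. The errors are summable, and $\widetilde E_\Lambda$ is obtained by adding up the integrals $\int_0^1e(t)dt$ along this chain.
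\end{proof}

\section{Proofs of Theorems \ref{MainTh} and \ref{SchwingerTh}}\label{Sec-Proof}

\begin{proof}[Proof of Theorem~\ref{SchwingerTh}]
In both (1) and (2) we may replace $\Phi$ by $\Phi_\mu$. Then (1) follows from Corollary~\ref{cor-moments} and \eqref{capeq}. The same bound controls all derivatives of $\ev\Omega$ with respect to the coefficients of the bosonic test functions. So Corollary~\ref{cor-conv} implies convergence of the sharp-time moments of finitely many modes. Together with (1) and a dyadic decomposition of the test functions, this gives convergence in $\mathcal S'$.

For (2), call the three factors $Y_0,Y_1,Y_2$. The last two have size $C/\ff_\mu$. By \eqref{DS},
\[
\ev{Y_0Y_1Y_2}=-\ev{J_\rb(g_0^\mu)\,Y_1Y_2}.
\]
We have $\|\cQ_\mu^{-1}g_j^\mu\|_{L^1}\leq C\mu^{-4}$, and likewise for the transpose of $\cQ_\mu^{-1}$. By \eqref{rem} and \eqref{forcesize}, we may therefore replace $J_\rb$ by the first order part of $F_{\mu,\rb}$, with an error $O(\mu^{-4-\theta/2})$. That part is $\frac\lambda2\xi_\mu^T\Gamma\xi_\mu$ plus a constant, and the constant drops out because $\int g_0=0$.

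Now apply \eqref{DS} to $Y_1$, and then to $Y_2$. The terms containing $J_\rf$ are $O(\mu^{-4-\theta})$, again by \eqref{rem} and \eqref{forcesize}. The contraction of $Y_1$ with $Y_2$ is multiplied by $\int g_0^\mu\ev{\xi_\mu^T\Gamma\xi_\mu}$, which vanishes by translation invariance. The contraction of $Y_j$ with $\xi_\mu(x)$ is the periodization of $g_j^\mu(x)$. Since the $g_j$ decay rapidly, we obtain
\[
\ev{Y_0Y_1Y_2}=\lambda\mu^{-4}\int g_0\,g_1^T\Gamma g_2+O(\mu^{-4-\theta/2}),
\]
and $\theta/2=\eps/4000$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainTh}]
Here $L$ is fixed, and constants may depend on it.

\emph{Step I:} The spectrum. By Corollary~\ref{cor-conv}, the eigenvalue counting measures of $H_\Lambda-\widetilde E_\Lambda$ are supported in a fixed half-line, and their Laplace transforms converge for all $\beta>0$. By the continuity theorem, they converge vaguely to a non-zero counting measure whose Laplace transform is the limit. Hence $E_\Lambda-\widetilde E_\Lambda$ converges. Moreover, the ordered eigenvalues $e_j(\Lambda)$ of $H_\Lambda-E_\Lambda$ converge to limits $e_j\in[0,\infty]$ that do not depend on $\chi$, and by Scheff\'e's lemma,
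\begin{equation}\label{scheffe}
\sum_j\bigl|e^{-\beta e_j(\Lambda)}-e^{-\beta e_j}\bigr|\to0 .
\end{equation}

\emph{Step II:} No weight escapes to infinite energy. Call $A$ a \emph{generator} if it is some $e^{i\varphi(g)}$, or the real or imaginary part of some $\psi_j(g)$. Let $A_{ij}$ be its matrix elements in an ordered eigenbasis of $H_\Lambda$. We claim that if $e_i<\infty$, then
\begin{equation}\label{tails}
\lim_{R\to\infty}\ \limsup_{\Lambda\to\infty}\sum_{j:\,e_j(\Lambda)\geq R}|A_{ji}|^2=0 .
\end{equation}
For $A=e^{i\varphi(g)}$ we have $A^*H_\Lambda A+AH_\Lambda A^*=2H_\Lambda+\|g\|^2$. Hence $A^*(H_\Lambda-E_\Lambda)A\leq2(H_\Lambda-E_\Lambda)+\|g\|^2$, which gives \eqref{tails}.

Let $A$ be a fermionic generator, and take $\beta=1$. Then $A=\xi_l(g)$ for a real trigonometric polynomial $g$ that does not depend on large $\Lambda$. Put $\mathcal G(\tau)=\ev{\xi_l(\tau,g)\xi_l(0,g)}$. By \eqref{DS}, $\mathcal G$ is the free covariance minus $\ev{(SJ_\rf)_l(\tau,g)\,\xi_l(0,g)}$. Let $\mu$ be large. On the finitely many modes of $g$, the kernel $S(\cdot+\tau)-S$ has total variation at most $C\tau$. After applying $\cQ_\mu^{-1}$, it has total variation at most $C(\tau+\mu^{-1})$.

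Split $J_\rf$ into the remainder $J_\rf-F_{\mu,\rf}$, the linear part of $F_{\mu,\rf}$ and its nonlinear part. The remainder is bounded by \eqref{rem}. The linear part has $\tn\cdot_\mu\leq C\mu^{1-\eps/2}$ and involves only the modes of $g$, which are bounded operators. The nonlinear part has size $C\mu^3$. So for small $\tau>0$,
\[
|\mathcal G(\tau)-\mathcal G(0+)|\leq C\bigl(\tau\mu^3+\mu^{-\eps/2}\bigr).
\]
With $\mu=\tau^{-1/4}$, this tends to zero as $\tau\to0$, uniformly in $\Lambda$. On the other hand, writing $e_j$ for $e_j(\Lambda)$,
\[
\bigl(\mathcal G(0+)-\mathcal G(\tau)\bigr)\sum_je^{-e_j}=\frac12\sum_{i,j}|A_{ji}|^2\bigl(e^{-(1-\tau)e_i}-e^{-(1-\tau)e_j}\bigr)\bigl(e^{-\tau e_i}-e^{-\tau e_j}\bigr).
\]
All summands are non-negative. For fixed $i$, small $\tau$ and $e_j\geq1/\tau$, the product of the two brackets is bounded below by a positive constant. This proves \eqref{tails}.

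\emph{Step III:} Limit points. Let $U_\Lambda^0\colon\mathcal H\to\ell^2(\mathbb N)$ map the eigenbasis to the standard basis. By Corollary~\ref{cor-moments}, $\ev{\varphi(g)^2}\leq C\|g\|^2$ on each finite-dimensional space of trigonometric polynomials. So the action of $e^{i\varphi(g)}$ on the $i$-th eigenvector is equicontinuous in $g$ if $e_i<\infty$.

By this fact, \eqref{tails} and a diagonal argument, every sequence $\Lambda\to\infty$ has a subsequence along which $U_\Lambda^0A(U_\Lambda^0)^*$ converges strongly, for all generators $A$, on the closed span of the basis vectors with $e_i<\infty$. The limits leave this subspace invariant. The set of generators is closed under adjoints, so the limits define a $*$-representation $\pi$ of $\mathfrak A$ there, with the continuity claimed in (2).

The anticommutation relations for infinitely many modes have no non-zero finite-dimensional representation. Hence all $e_j$ are finite. Let $\mathcal H_{\rm ren}=\ell^2(\mathbb N)$ and $H=\operatorname{diag}(e_j)$. By \eqref{scheffe}, (1) holds for $U_\Lambda^0$.

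\emph{Step IV:} Uniqueness. For generators $A_j$ and times $\tau_j>0$, Corollary~\ref{cor-conv} shows that
\[
\Tr\bigl(\pi(A_1)e^{-\tau_1H}\cdots\pi(A_n)e^{-\tau_nH}\bigr)
\]
is the same for all limit points and all $\chi$. By uniqueness of Laplace transforms, this remains true when the factors $e^{-\tau_jH}$ are replaced by eigenprojections of $H$.

We now use the theorem of Specht and Wiegmann \cite{Wi}: two families of $n\times n$ matrices are simultaneously unitarily equivalent if corresponding words in the matrices and their adjoints have equal traces. Given two limit points and $R<\infty$, it yields a unitary on the range of $\one_{H\leq R}$ that commutes with $H$ and intertwines the compressions of all generators. The eigenspaces of $H$ are finite-dimensional, so we can let $R\to\infty$ along a subsequence. Thus any two limit points are related by a unitary that commutes with $H$.

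Fix one limit point $\pi$, and a metric for strong convergence of a countable dense set of generators. Consider the distance from $\pi$ to the representations $A\mapsto UU_\Lambda^0A(UU_\Lambda^0)^*$, where $U$ is a unitary commuting with $H$. Its infimum over $U$ tends to zero, since otherwise Step III would produce an inequivalent limit point. Choose $U_\Lambda=UU_\Lambda^0$ with $U$ almost minimizing. Then (2) holds, and (1) is preserved because $U$ commutes with $H$.
\end{proof}

\appendix

\section{Useful Estimates}\label{App}

\begin{lem}\label{lem-cov}
For every $j$,
\begin{align*}
|\dot B_\mu(x)|&\leq C\mu^2(1+\mu|x|)^{-j},&\|\cQ_\mu^{-1}\dot B_\mu\|_\mu&\leq C\mu^{-2},\\
|\dot S_\mu(x)|&\leq C\mu^{3-\eps}(1+\mu|x|)^{-j},&\|\cQ_\mu^{-1}\dot S_\mu\|_\mu&\leq C\mu^{-1-\eps}.
\end{align*}
The part of $\dot S_\mu$ that is odd in $m$ gains a factor $\mu^{-1}$. Periodization changes $\mu^{-2}\dot B_\mu(x)$ and $\mu^{\eps-3}\dot S_\mu(x)$ by at most $C\mu^{-M}(1+\mu|x|)^M$. The same bounds, with $\mu=\Lambda$, hold for the covariance $\partial_t\cC$ of Section~\ref{Sec-Cutoff}.
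\end{lem}

\begin{proof}
In the variables $(\tau,k)$, the kernels are supported in $\mu\leq|k|\leq2\mu$. They are bounded by $C\mu^{-1}e^{-\mu|\tau|/2}$ and $C\mu^{-\eps}e^{-\mu|\tau|/2}$, and each $k$-derivative gains $\mu^{-1}$. Integration by parts gives the pointwise bounds. The gain for the odd part is visible in \eqref{Sexpl}.

A derivative in $\mathbf x$ costs a factor $\mu$, and so does a derivative in $\tau$ away from $\tau=0$. In addition, $\partial_\tau^2\dot B_\mu$ contains $-\delta(\tau)\dot\sigma_\mu\chi_\Lambda^2$ and $\partial_\tau\dot S_\mu$ contains $\delta(\tau)\dot\sigma_\mu w$. These measures have norms $C$ and $C\mu^{-\eps}$. This proves the norm bounds. For the periodization, use $(1+\mu|x+n|)^{-M}\leq(1+\mu|x|)^M(\mu L_0)^{-M}$ for each non-zero period $n$. The covariance $\partial_t\cC$ has the same form on a shell of radius comparable to $\Lambda$.
\end{proof}

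\begin{lem}\label{lem-Q}
Let $\nu\geq\mu$. The kernel of $\cQ_\mu\cQ_\nu^{-1}$ is a probability measure with $\|\cQ_\mu\cQ_\nu^{-1}\|_\mu\leq C$. If $W$ has two legs and its moments of order less than $d$ vanish, then $\tn W_\mu\leq C(\mu/\nu)^d\tn W_\nu$.
\end{lem}

\begin{proof}
In each coordinate,
\[
(1+\partial/\nu)(1+\partial/\mu)^{-1}=(1-\mu/\nu)(1+\partial/\mu)^{-1}+\mu/\nu .
\]
This proves the first claim. It also shows that $Q_\mu Q_\nu^{-1}=Q_\mu+(\mu/\nu)Y$ with $\|Y\|_\mu\leq C$.

Put $W'=\cQ_\nu W$, whose moments of order less than $d$ also vanish. For $1\leq j\leq d$, the derivatives of $Q_\mu^j$ of order $j$ are measures of norm $C\mu^j$. So the translate of $Q_\mu^j$ by $y$ differs from its Taylor polynomial of degree $j-1$ in $y$ by a kernel of norm at most
\[
C(\mu|y|)^j(1+\mu|y|)^{M-j}\leq C(\mu/\nu)^j(1+\nu|y|)^M .
\]
Hence $\|Q_\mu^jW'\|_\mu\leq C(\mu/\nu)^j\|W'\|_\nu$. Now expand $\cQ_\mu W=(Q_\mu+(\mu/\nu)Y)^dW'$.
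\end{proof}

\begin{lem}\label{lem-G}
For $a\in\RR$ and $A=\lambda a\Gamma$, the operator $G_a=(1+SA)^{-1}S$ satisfies
\begin{equation}\label{traceG}
\tfrac12\tr\Gamma G_a(0,k)=2w\,\rho_k(m+\lambda aw).
\end{equation}
Let $|a|\leq2h_\mu$ and $\kappa=\mu^{1-\gamma}$. For $\nu\geq\kappa$,
\[
\bigl|\bigl((\sigma_{2\nu}-\sigma_\nu)G_a\bigr)(x)\bigr|\leq C\mu^{10\gamma}\,\nu^{3-\eps}(1+\nu|\mathbf x|)^{-5}e^{-\nu|\tau|/2}.
\]
Consequently $(1-\sigma_\kappa)G_a$ has a majorant whose integral against $1+\kappa|x|$ is at most $C\mu^{10\gamma}\kappa^{-1-\eps}$, and periodization changes its value at $0$ by $O(1)$. All this remains true with $w$ replaced by $(1-\sigma_\mu)w$, which turns $G_a$ into $G_a^>$.
\end{lem}

\begin{proof}
We have $G_a=w(\partial_\tau+\Dir+\lambda aw\Gamma)^{-1}$. So $G_a$ is given by \eqref{Sexpl}, with $m$ replaced by $m+\lambda aw$ and $\omega$ by the length of the vector $v=(k,m+\lambda aw)$, the prefactor $w$ being unchanged. Taking the trace over the eight components gives \eqref{traceG}.

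On the shell we have $|v|\geq\nu$ and $|\partial_k^jv|\leq C\mu^{2\gamma}\nu^{1-j}$ for $j\geq1$, because $h_\mu\leq\mu^{2\gamma}\kappa^{1+\eps}$. By the chain rule, $|\partial_k^jG_a|\leq C\mu^{2j\gamma}\nu^{-\eps-j}e^{-\nu|\tau|/2}$. Integrate by parts five times. The consequences follow by summing over $\nu=2^i\kappa$.
\end{proof}

\begin{lem}\label{lem-K}
In the setting of Subsection~\ref{subsec-eff}, with $\|\cdot\|$ the total variation,
\[
\|\nabla K\|\leq\frac C\ell,\qquad\|\widetilde K\cQ^{-1}\|\leq C,\qquad\|\widetilde K-K\|\leq C\mu^{-\eps/2+2\theta}.
\]
The spatial periodization of $K$ satisfies $\int_\RR\|K(\tau,\cdot)\|_{L^2(\TT_L^3)}d\tau\leq C\ell^{-3/2}$.
\end{lem}

\begin{proof}
The first bound follows by scaling. For the second, let spatial derivatives act on $\sigma_\mu$, and use $\mu\ell\geq1$ and
\[
\partial_\tau^2K=\ell^{-2}(K-\delta)+(m_\rb^2-\Delta_{\mathbf x})K .
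\]
The kernel of $\sigma_\mu\chi_\Lambda^2$ has integral $1$ and first absolute moment at most $C(\mu^{-1}+\Lambda^{-1})$. With the first bound, this gives the third.

Finally, $K(\tau,k)=\ell^{-2}e^{-|\tau|\varpi}/(2\varpi)$, where $\varpi=(k^2+m_\rb^2+\ell^{-2})^{1/2}$. Summing over dyadic shells gives $\|K(\tau,\cdot)\|_{L^2}^2\leq C\ell^{-4}|\tau|^{-1}e^{-|\tau|/\ell}$, and the last bound follows.
\end{proof}

\end{document}
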